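# Big cotangent bundles from coverings with slowly growing potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Esnault asked whether a projective manifold with infinite fundamental group has a nonzero symmetric differential. We prove that the cotangent bundle is big whenever some Galois covering carries a potential of slow growth and product sets in its deck group are almost as large as possible. No linear representation and no curvature condition is needed. In particular, every weakly Kähler hyperbolic manifold whose fundamental group has subexponential decay has big cotangent bundle. For groups with rapid decay any growth exponent below two suffices, and the exponent two is sharp.

## 1. Introduction

### 1.A. Surfaces in abelian threefolds

We call a vector bundle $E$ *big* if the tautological class on $\mathbb P(E)$ is big. A large fundamental group and an ample canonical bundle are not enough to make $\Omega_X$ big.

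**1.1. Example.** Let $X$ be a smooth ample surface in an abelian threefold. The conormal sequence
$$0\to K_X^{-1}\to \mathcal O_X^{\oplus 3}\to\Omega_X\to 0$$
shows that $\Omega_X$ is nef and that $c_1^2=c_2$. Hence $\Omega_X$ is not big. The universal cover of $X$ is a closed hypersurface in $\mathbb C^3$, with Kähler potential $|z|^2$.

We show that, for a large class of groups, this failure requires potentials of essentially quadratic growth.

**1.2. Definition.** Let $X$ be a projective manifold with a Kähler form $\omega$. Let $M\to X$ be a connected Galois étale covering, and let $\rho$ be the distance to a point of $M$. A *potential* on $M$ is a pair $(\beta,\psi)$ such that:

- $\beta$ is a smooth real $1$-form;
- $\psi:M\to[-\infty,\infty)$ is continuous and not identically $-\infty$;
- on $\{\psi>-\infty\}$ the function $\psi$ is smooth and
$$(d\beta)^{1,1}+dd^c\psi\ \geq\ \omega. \tag{1}$$

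The potential is *hyperbolic* if $\beta$ is bounded and $\psi\le C(1+\rho)$. It is *subquadratic* if both $|\beta|^2$ and $\psi$ are at most $C(1+\rho)^a$ for some $a\in[0,2)$.

The existence of such potentials does not depend on $\omega$. For a finitely generated group $\Gamma$ with a word metric, set
$$\Phi_\Gamma(r):=\max_{A,B}\frac{|A|\,|B|}{|AB|},$$
where $A$ and $B$ range over the nonempty subsets of the ball of radius $r$.

**1.3. Theorem.** *Let $X$ be a projective manifold of positive dimension. Let $M\to X$ be a connected Galois étale covering with group $\Gamma$, and let $(\beta,\psi)$ be a potential on $M$. Assume that one of the following holds:*

*(a) the potential is hyperbolic and $\log\Phi_\Gamma(r)=o(r)$;*

*(b) the potential is subquadratic and $\Phi_\Gamma$ is bounded by a polynomial.*

*Then $\Omega_X$ is big.*

*More generally, let $V$ be a projective manifold of positive dimension, and let $g:V\to X$ be generically finite onto its image. If $\psi$ is not identically $-\infty$ over $g(V)$, then $g^*\Omega_X$ and $\Omega_V$ are big.*

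In Example 1.1 we have $\Gamma=\mathbb Z^6$, so $\Phi_\Gamma$ is polynomially bounded. Thus (b) becomes false for $a=2$. A product of two curves of genus at least two shows that "big" cannot be replaced by "ample".

### 1.B. Nonvanishing and the fundamental group

Höring and Peternell [HP20] asked when positivity of the cotangent bundle produces symmetric differentials. Cao and Höring [CH23] studied this problem for abelian fibrations, and Seo [Seo24] for elliptic surfaces. In [CH23] one source of differentials is an étale cover of positive irregularity. The general form of this phenomenon is the following.

**1.4. Question** (Esnault, see [BKT13]). Let $X$ be a projective manifold with infinite fundamental group. Is $H^0(X,S^m\Omega_X)\neq0$ for some $m>0$?

Brunebarbe, Klingler and Totaro [BKT13] proved this when $\pi_1(X)$ has a linear representation with infinite image. They also proved bigness for generically immersive period maps, and for Kähler metrics of nonpositive bisectional curvature whose holomorphic sectional curvature is negative at some point. Linear representations cannot settle the question, since Hu and Wu [HW26] construct projective surfaces whose fundamental group is infinite and has no nontrivial finite quotient. For arbitrary groups, Brunebarbe and Campana [BC16] obtain a section of $S^m\Omega^q_X$ for some unspecified $q$.

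A compact Kähler manifold is *Kähler hyperbolic* if some Kähler form has a bounded primitive on the universal cover [Gro91]. It is *weakly Kähler hyperbolic* if this holds for a smooth form in a nef and big class. Such manifolds are of general type, hence projective [BDET24].

A finitely generated group has *subexponential decay* [KPT25] if there is a subexponential function $P$ such that
$$\|f*h\|_2\le P(r)\,\|f\|_2\,\|h\|_2 \tag{2}$$
whenever $f$ is supported in the ball of radius $r$. It has *rapid decay* [Jol90] if $P$ can be taken polynomial. For these groups we pass from bigness of $K_X$ to bigness of $\Omega_X$.

**1.5. Corollary.** *Let $X$ be a weakly Kähler hyperbolic manifold such that $\pi_1(X)$ has subexponential decay. Then $\Omega_X$ is big. If $X$ is Kähler hyperbolic, then $g^*\Omega_X$ and $\Omega_V$ are big for every desingularisation $g:V\to X$ of a positive-dimensional subvariety.*

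**1.6. Corollary.** *Let $Y$ be a projective manifold. Assume that a finite étale cover of $Y$ has a nonconstant morphism to a Kähler hyperbolic manifold whose fundamental group has subexponential decay. Then $H^0(Y,S^m\Omega_Y)\ne0$ for some $m>0$.*

The proof takes place on the covering $Z=(M\times M)/\Gamma$ of $X\times X$. It contains a compact copy of the diagonal, with conormal bundle $\Omega_X$. Let $n=\dim X$. If $\Omega_X$ is not big, then vanishing to order $2m$ along the diagonal imposes $O(m^{2n-1})$ conditions on sections of a fixed positive line bundle. We show that these conditions force the sections to be small at $m^{2n-o(1)}$ separated points, which is impossible.

The comparison of $L^2$ sections on an infinite covering with jets along a compact subvariety is due to Napier and Ramachandran [NR98]. The covering $Z$ is also used, for a spectral argument, in [OAI26]. Our main estimate, Lemma 3.2, combines Gromov's integration by parts [Gro91] with the Stokes argument behind the bounds for the Diederich–Fornaess index in [AB15, FS16]. The cross terms of the two computations cancel, and this is what allows $\psi$ to have poles.

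### 1.C. Examples

Rapid decay holds for hyperbolic groups [Jol90, dlH88], for mapping class groups [BM11], and for groups acting properly and cocompactly on CAT(0) cube complexes [CR05]. It passes to finite products and to finitely generated subgroups.

**1.7. Example.** Let $X$ be projective, and let $X\to N$ be a continuous map to a closed Riemannian manifold of negative curvature. Assume that some class in $H^2(N,\mathbb R)$ pulls back to a big $(1,1)$-class. Closed $2$-forms on $N$ have bounded primitives on its universal cover [Gro91]. By Lemmas 2.2 and 2.3, Theorem 1.3(a) applies to the covering defined by $\pi_1(X)\to\pi_1(N)$.

**1.8. Example.** Let $L$ be ample on $X$. Assume that $L^{-1}$ has a nonzero holomorphic section $s$ on $M$ with $\log|s|\le C(1+\rho)^a$ for some $a<2$. Then $(0,\log|s|^2)$ is a subquadratic potential. So $\Omega_X$ is big if $\Gamma$ has rapid decay.

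### 1.D. Outlook – the two hypotheses

We do not answer Question 1.4 in general, and we do not know whether the hypothesis on $\pi_1(X)$ can be removed from Corollary 1.5. Section 3 uses no assumption on $\Gamma$. The function $\Phi_\Gamma$ enters only in the last step of the proof, where two finite subsets of $\Gamma$ are multiplied.

## 2. Notation and basic results

Manifolds are connected. Forms, bundles and metrics are pulled back to coverings without change of notation. We refer to [Dem12] for $L^2$ estimates on complete Kähler manifolds, Richberg's approximation theorem and the Chern–Levine–Nirenberg inequalities.

For a real $1$-form $\sigma$ put $\sigma^c=\frac i2(\sigma^{0,1}-\sigma^{1,0})$, and put $d^cf=(df)^c$. Thus $dd^c=i\partial\bar\partial$ and $(\sigma^c)^c=-\sigma/4$. A function $u$ is *$\omega$-psh* if $\omega+dd^cu\ge0$. Curvature is normalised so that $\log|s|^2$ is $\omega$-psh for every holomorphic section $s$ of a line bundle with curvature $\omega$.

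For a Galois covering $M\to X$ with group $\Gamma$, we fix a compact set $F\subset M$ with $\Gamma F=M$. If $\gamma F$ meets $\{\rho\le R\}$, then $\gamma$ has word length $O(1+R)$ by the Švarc–Milnor lemma.

**2.1. Lemma.** *Let $V$ be a projective manifold of dimension $k\ge1$. Let $E$ be a vector bundle of rank $n$ on $V$, and let $A$ be a line bundle. If $E$ is not big, then*
$$\sum_{j<m}h^0(V,S^jE\otimes A)=O(m^{k+n-1}).$$

*Proof.* Let $\zeta$ be the tautological class on $\pi:\mathbb P(E)\to V$. Choose an ample divisor $H$ such that $|H+\pi^*A|$ contains a smooth divisor $D$. Since $\zeta$ is not big, $j\zeta-H$ has no sections for $j\geq 0$. Hence the sections of $j\zeta+\pi^*A$ inject into those of its restriction to $D$. Since $\dim D=k+n-2$, the statement follows. ∎

The next observation is Sapir's [Sap15].

**2.2. Lemma.** *If $\Gamma$ satisfies (2), then $\Phi_\Gamma(r)\le P(r)^2$.*

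*Proof.* By Cauchy–Schwarz,
$$|A||B|=\|1_A*1_B\|_1\le|AB|^{1/2}\|1_A*1_B\|_2\le P(r)\big(|AB||A||B|\big)^{1/2}.\qquad ∎$$

**2.3. Lemma.** *Let $M\to X$ be a connected Galois étale covering of a projective manifold.*

*(i) If a smooth form $\alpha$ in a big $(1,1)$-class has a bounded primitive on $M$, then $M$ has a hyperbolic potential. If $\alpha$ is Kähler, one can take $\psi=0$.*

*(ii) Let $(\beta,\psi)$ be a hyperbolic (resp. subquadratic) potential, and let $g:V\to X$ be as in Theorem 1.3. Then some component $M'$ of $V\times_XM$ has a hyperbolic (resp. subquadratic) potential $(\beta',\psi')$. The lift $\tilde g:M'\to M$ maps $\{\psi'>-\infty\}$ into $\{\psi>-\infty\}$.*

*Proof.* (i) By Demailly's regularisation theorem [Dem92], there are $N>0$ and a function $\psi\le0$ on $X$ with $N\alpha+dd^c\psi\ge\omega$. It can be chosen smooth outside a proper analytic subset, along which it has logarithmic poles. Take for $\beta$ a bounded primitive of $N\alpha$.

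(ii) Choose $M'$ such that $\psi\circ\tilde g\not\equiv-\infty$. The class of $g^*\omega$ is big. As in (i), we find $N$ and $\psi_V\le0$ with $Ng^*\omega+dd^c\psi_V\ge\omega_V$, where $\omega_V$ is a Kähler form on $V$. Set
$$\beta'=N\tilde g^*\beta,\qquad \psi'=N\psi\circ\tilde g+\psi_V.$$
The growth conditions are preserved because $\tilde g$ is Lipschitz. ∎

**2.4. Lemma.** *Let $Z\to Y$ be an étale covering of a projective manifold. Let $A$ be a sufficiently high power of a positive Hermitian line bundle on $Y$, and let $\mathcal H$ be the space of $L^2$ holomorphic sections of $A$ on $Z$. Then the elements of $\mathcal H$ are bounded, and there are $\eta\in(0,1)$ and $C>0$ with the following property.*

*Let $\mathcal H'\subset\mathcal H$ be a closed subspace of codimension $d$. Let $z_1,\dots,z_N\in Z$ be points at mutual distance at least $2$ such that*
$$|s(z_j)|\le\eta\sup|s|\qquad\text{for all } s\in\mathcal H' \text{ and all } j.$$
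*Then $N\le Cd$.*

*Proof.* There is a constant $C_0\ge1$ such that for every $z\in Z$:

- $|s(z)|^2\le C_0\int_{B(z,1)}|s|^2$ for every holomorphic section $s$;
- there is an $s\in\mathcal H$ with $|s(z)|=1$ and $\|s\|_2^2\le C_0$.

The first statement is the mean value inequality. For the second, cut off a local frame near $z$ and correct it by the $L^2$ estimate for $\bar\partial$, using a weight with a logarithmic pole at $z$. The constants are uniform because all local data are lifted from finitely many charts of $Y$.

Set $\eta=1/(2C_0)$, and let $e_1,\dots,e_d$ be an orthonormal basis of $\mathcal H'^\perp$. Take $s$ as in the second statement for $z=z_j$. Its component in $\mathcal H'$ has sup norm at most $C_0$, so it has norm at most $1/2$ at $z_j$. Its component in $\mathcal H'^\perp$ therefore has norm at least $1/2$ at $z_j$. By Cauchy–Schwarz, $\sum_i|e_i(z_j)|^2\ge1/(4C_0)$. Hence
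$$\int_{B(z_j,1)}\sum_i|e_i|^2\ge \frac1{4C_0^2}.$$
These balls are disjoint, so $N\le4C_0^2d$. ∎

## 3. Sublevel sets of quasi-plurisubharmonic functions

In this section $X$ is a projective manifold of dimension $n\geq1$, and $M\to X$ is a connected Galois étale covering with arbitrary group $\Gamma$. We fix a potential $(\beta,\psi)$ and a nonempty open set $U\Subset\{\psi>-\infty\}$. We say that a function $u$ on $M$ has *depth $m$* if it is smooth and $\omega$-psh, and
$$-2m\le u\le0\ \text{ on } M,\qquad u\le -m\ \text{ on } U.$$

**3.1. Theorem.** *Assume that the potential is hyperbolic (resp. subquadratic). Let $q<n$ and $\Lambda>0$. There is a constant $C$ such that the following holds for all large $m$ and every $u$ of depth $m$. The set $\{u\le-\Lambda\}$ meets $\gamma F$ for at least $m^q$ elements $\gamma\in\Gamma$ of length at most $C\log m$ (resp. $(\log m)^C$).*

We start with a weighted Poincaré inequality.

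**3.2. Lemma.** *Let $0<p<n$. There is a constant $C_1=C_1(p,n)$ with the following property. Let $\epsilon>0$, and let $\phi$ be a smooth function on $M$ such that*
$$\theta:=2\epsilon\omega+dd^c\phi\ \ge\ d\phi\wedge d^c\phi.$$
*Let $\chi$ be a compactly supported Lipschitz function. Let $\tau\ge C_1\epsilon$, and assume that $C_1\tau|\beta|^2\le1$ on the support of $\chi$. Then, with $w=e^{-p\phi+\tau\psi}$,*
$$\tau\int\chi^2w\,\omega\wedge\theta^{n-1}\ \le\ C_1\int w\,d\chi\wedge d^c\chi\wedge\theta^{n-1}.$$

*Proof.* Assume first that $\psi$ is smooth. The form $T=\theta^{n-1}$ is closed and positive. Hence
$$\langle\sigma,\sigma'\rangle:=\int\chi^2w\,\sigma\wedge\sigma'^c\wedge T$$
is a symmetric semipositive bilinear form on real $1$-forms. Write $\beta=\sigma_0^c$ and set
$$I=\int\chi^2w\,\omega\wedge T,\qquad S=4\int w\,d\chi\wedge d^c\chi\wedge T,$$
$$x=\|d\phi\|,\qquad y=\|d\psi\|,\qquad z=\|\sigma_0\|.$$
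By Stokes' theorem and Cauchy–Schwarz, every smooth real $1$-form $\sigma$ satisfies
$$\int\chi^2w\,d(\sigma^c)\wedge T=-\int d(\chi^2w)\wedge\sigma^c\wedge T\ \le\ \langle p\,d\phi-\tau\, d\psi,\sigma\rangle+\sqrt S\,\|\sigma\|. \tag{3}$$

The form $d\phi\wedge d^c\phi$ has rank at most one and is dominated by $\theta$. Therefore
$$n\,d\phi\wedge d^c\phi\wedge T\le\theta\wedge T.$$
Applying (3) to $\sigma=d\phi$, we get
$$(n-p)x^2+\tau\langle d\phi,d\psi\rangle\le2\epsilon I+\sqrt S\,x. \tag{4}$$

Next apply (3) to $\sigma=\sigma_0+d\psi$, for which $d(\sigma^c)=d\beta+dd^c\psi$. Since $T$ has type $(n-1,n-1)$, inequality (1) gives
$$I\le p\langle d\phi,d\psi\rangle-\tau y^2+\sqrt S\,y+z\big(px+\tau y+\sqrt S\big). \tag{5}$$

Add $p$ times (4) to $\tau$ times (5). The terms $\langle d\phi,d\psi\rangle$ cancel. With $Q=\sqrt S+\tau z$ we obtain
$$\tau I+p(n-p)x^2+\tau^2y^2\le2p\epsilon I+Q(px+\tau y)+\tau z\sqrt S.$$
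Completing the squares in $x$ and $y$ yields
$$\tau I\le2n\epsilon I+C(S+\tau^2z^2),$$
where $C$ depends only on $p$ and $n$. Moreover $z^2\le C'b^2I$, where $C'$ is an absolute constant and $b$ is the supremum of $|\beta|$ on the support of $\chi$. If $C_1$ is large, the terms containing $I$ on the right add up to at most $\tau I/2$. This proves the smooth case.

In general, choose a smooth convex function $h$ that is constant on $[-\infty,-2]$ and equals the identity on $[0,\infty)$. The functions $\psi_j=h(\psi+j)-j$ are smooth on $M$, and
$$(d\beta)^{1,1}+dd^c\psi_j\ \ge\ \omega+\big(1-h'(\psi+j)\big)\big((d\beta)^{1,1}-\omega\big).$$
The last term is bounded on the support of $\chi$, uniformly in $j$. It vanishes outside $\{\psi\le-j\}$, and on this set $e^{\tau\psi_j}\le e^{-\tau j}$. So the argument above applies to $\psi_j$, with an additive error in (5) that tends to zero. We conclude by dominated convergence. ∎

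We may shrink $U$ and move the base point, so we assume from now on that $\rho\le1$ on $U$.

**3.3. Proposition.** *Let $0<p<n$. There are constants $c\in(0,1)$ and $c'>0$ with the following property. Let $0<\tau\le1$, $0<\epsilon\le c\tau$ and $m\ge10/\epsilon$. Set*
$$R=\frac{n\log m}{\sqrt{c\tau}},\qquad\Psi=\max\Big(0,\sup_{\rho\le R}\psi\Big),$$
*and assume that $\tau|\beta|^2\le c$ on $\{\rho\le R\}$. For a function $u$ of depth $m$, let $E$ be the set of $\gamma\in\Gamma$ such that $\gamma F$ meets $\{\rho\le R,\ u\le-1/\epsilon\}$. Then*
$$|E|\ \ge\ c'\epsilon^{2n}e^{-\tau\Psi}m^p.$$

*Proof.* In this proof $C$ denotes constants independent of $c,\tau,\epsilon,m$ and $u$. Put $\phi=-\log(1-\epsilon u)$. Since $1-\epsilon u\ge1$ and $dd^cu\ge-\omega$, we have
$$\theta:=2\epsilon\omega+dd^c\phi\ \ge\ \epsilon\omega+d\phi\wedge d^c\phi,\qquad -\log(3m)\le\phi\le0.$$
Fix a smooth function $\kappa:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\log2,\infty)$. Then $\kappa(\phi)$ is supported in $\{u\le-1/\epsilon\}$. With $\delta=\sqrt{c\tau}$, set
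$$\xi=\max\big(e^{-\delta\rho}-e^{-\delta R},0\big),\qquad\chi=\kappa(\phi)\,\xi.$$
Note that $e^{-\delta R}=m^{-n}$. The support of $\chi$ is compact and is covered by the sets $\gamma F$ with $\gamma\in E$.

For small $c$, Lemma 3.2 applies. We keep the notation $w$, $T$, $I$ of its proof. Almost everywhere on $\{\rho\le R\}$ we have $|d\xi|^2\le2\delta^2(\xi^2+m^{-2n})$. Hence
$$\tau I\le C\delta^2I+C(S_1+S_2),$$
where
$$S_1=\int\xi^2\kappa'(\phi)^2w\,d\phi\wedge d^c\phi\wedge T,\qquad S_2=m^{-2n}\int_{\rho\le R}\kappa(\phi)^2w\,\omega\wedge T.$$
Since $\delta^2=c\tau$, for small $c$ this gives
$$\tau I\le C(S_1+S_2). \tag{6}$$

To bound $S_1$ and $S_2$ we use the Chern–Levine–Nirenberg inequalities. If $f$ is continuous and $2\omega$-psh on $M$, and $|f|\le H$ with $H\ge1$, then
$$\int_{\gamma F}(2\omega+dd^cf)^j\wedge\omega^{n-j}\le CH^j.$$
The constant is independent of $\gamma$ because $\omega$ is $\Gamma$-invariant. Note also that $0\le\theta\le2\omega+dd^c\phi$.

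The integrand of $S_1$ is supported where $\phi\ge-1$, and it is at most $Ce^{\tau\Psi}\theta^n$. Taking $f=\max(\phi,-2)$ gives
$$S_1\le Ce^{\tau\Psi}|E|.$$
Taking $f=\phi$ gives
$$S_2\le Cm^{-2n}(3m)^p(\log 3m)^{n-1}e^{\tau\Psi}|E|\le Ce^{\tau\Psi}|E|.$$

Finally we bound $I$ from below. On $U$ we have $\kappa(\phi)=1$, $\xi\ge1/4$, $e^{-p\phi}\ge(\epsilon m)^p$ and $\theta\ge\epsilon\omega$. The function $\psi$ is bounded below there. Hence
$$I\ge C^{-1}\epsilon^{n-1+p}m^p.$$
Since $\tau\ge\epsilon$, the statement follows from (6). ∎

*Proof of Theorem 3.1.* Choose $p$ with $\max(q,0)<p<n$, and apply Proposition 3.3 with $\epsilon=\min(c\tau,1/\Lambda)$. The elements of $E$ have length $O(R)$, so it remains to choose $\tau$.

*1st case. The potential is hyperbolic.* We take for $\tau$ a small constant. Then $\tau|\beta|^2\le c$, we have $R=O(\log m)$, and
$$\tau\Psi\le C+C\sqrt\tau\log m$$
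with $C$ independent of $\tau$. If $C\sqrt\tau<p-q$, then $|E|\ge m^q$ for large $m$.

*2nd case. The potential is subquadratic, with exponent $a<2$.* Choose $l>0$ with $a(l+1)<2l$, and set $\tau=(\log m)^{-2l}$. Then $R=O\big((\log m)^{l+1}\big)$ and $\tau(1+R)^a\to0$. So for large $m$ the condition on $\beta$ holds and $\tau\Psi\le1$. Since $1/\epsilon$ is bounded by a power of $\log m$, we again get $|E|\ge m^q$ for large $m$. ∎

## 4. Bigness and nonvanishing

### 4.A. A product argument

Let $L$ be a Hermitian line bundle on a complex manifold $M$, and let $o\in M$. Denote by $\mathcal B_m$ the space of bounded holomorphic sections of $L$ that vanish to order at least $m$ at $o$. For $\eta\in(0,1)$ set
$$D_m(M,\eta):=\{x\in M\ :\ |s(x)|\le\eta\sup|s|\ \text{ for all } s\in\mathcal B_m\}.$$
The next lemma is a coarse analogue of the product property of the pluricomplex Green function [Edi97].

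**4.1. Lemma.** *Let $(M',L',o')$ and $(M,L,o)$ be two such triples. Let $K$ be a bounded holomorphic section of $L'\boxtimes L$ that vanishes to order at least $2m$ at $(o',o)$. Then*
$$|K|\le3\eta\sup|K|\qquad\text{on } D_m(M',\eta)\times D_m(M,\eta).$$

*Proof.* We may assume $\sup|K|\le1$. Let $(x,y)$ be a point of the product, and identify $L'_x$ isometrically with $\mathbb C$.

Evaluation at $x$ has norm at most $\eta$ on $\mathcal B'_m$. By Hahn–Banach, its restriction to $\mathcal B'_m$ extends to a functional $r$ of norm at most $\eta$ on all bounded holomorphic sections of $L'$. The functional $\ell=\mathrm{ev}_x-r$ has norm at most $2$ and vanishes on $\mathcal B'_m$. It is therefore a linear combination of derivatives of order less than $m$ at $o'$.

It follows that $s(y'):=\ell\big(K(\cdot,y')\big)$ is a holomorphic section of $L$, bounded by $2$, which vanishes to order at least $m$ at $o$. Hence $|s(y)|\le2\eta$. Finally, $|K(x,y)-s(y)|=|r(K(\cdot,y))|\le\eta$. ∎

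**4.2. Proposition.** *Let $M\to X$ be as in Section 3, with a hyperbolic (resp. subquadratic) potential. Let $L$ be a positive Hermitian line bundle on $X$, and let $o\in\{\psi>-\infty\}$. Fix $\eta\in(0,1)$. There is a constant $C$ such that, for all large $m$, the set $D_m(M,\eta)$ meets $\gamma F$ for at least $m^{n-1/4}$ elements $\gamma$ of length at most $C\log m$ (resp. $(\log m)^C$).*

*Proof.* After rescaling the potential, we may assume that $\omega$ is the curvature of $L$. Put
$$v=\max\Big(-2m,\ \sup\big\{\log|s|^2:\ s\in\mathcal B_m,\ \sup|s|\le1\big\}\Big).$$
By the Cauchy estimates this family of sections is locally equicontinuous. So $v$ is continuous and $\omega$-psh, and $-2m\le v\le0$. By the Schwarz lemma, $v=-2m$ on a neighbourhood $U\Subset\{\psi>-\infty\}$ of $o$ that does not depend on $m$.

By Richberg's theorem there is a smooth $2\omega$-psh function $v'$ with $v-1\le v'\le v$. Then $u=v'/2$ has depth $m$. If $u(x)\le-\Lambda$, then $|s(x)|\le e^{1/2-\Lambda}\sup|s|$ for all $s\in\mathcal B_m$. Choose $\Lambda$ with $e^{1/2-\Lambda}\le\eta$ and apply Theorem 3.1. ∎

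### 4.B. Jets along the graph

*Proof of Theorem 1.3.* Let $k=\dim V$ and $n=\dim X$. Let $\tilde g:M'\to M$ and $(\beta',\psi')$ be given by Lemma 2.3(ii). The deck group $\Gamma'$ of $M'\to V$ is a finitely generated subgroup of $\Gamma$, and $\tilde g$ is $\Gamma'$-equivariant.

The inclusion $\Gamma'\subset\Gamma$ is Lipschitz, so $\Phi_{\Gamma'}(r)\le\Phi_\Gamma(Cr)$. Thus $M'\to V$ also satisfies (a), respectively (b). It is therefore enough to show that $g^*\Omega_X$ is big. The statements on $\Omega_X$ and $\Omega_V$ follow by applying this to the identity maps of $X$ and $V$. We argue by contradiction and assume that $g^*\Omega_X$ is not big.

*Step 1. The upper bound.* Consider the étale covering
$$Z:=(M'\times M)/\Gamma'\longrightarrow V\times X,$$
where $\Gamma'$ acts diagonally. The graph of $\tilde g$ descends to a compact submanifold $\Delta\subset Z$. It is isomorphic to $V$, and its conormal bundle is $g^*\Omega_X$.

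Choose positive Hermitian line bundles $L'$ on $V$ and $L$ on $X$ such that Lemma 2.4 applies to $A=L'\boxtimes L$. Let $\eta$ be the constant of that lemma. Let $\mathcal H_m\subset\mathcal H$ be the closed subspace of sections vanishing to order at least $2m$ along $\Delta$. Filtering by the order of vanishing and using Lemma 2.1, we get
$$\operatorname{codim}\mathcal H_m\le\sum_{j<2m}h^0\big(V,S^jg^*\Omega_X\otimes L'\otimes g^*L\big)=O(m^{k+n-1}). \tag{7}$$

*Step 2. Points where $\mathcal H_m$ is small.* Choose $o'\in M'$ with $\psi'(o')>-\infty$, and set $o=\tilde g(o')$. Let $F'\subset M'$ be compact with $\Gamma'F'=M'$. Put $r(m)=C\log m$ in case (a) and $r(m)=(\log m)^C$ in case (b), with $C$ large.

For large $m$, Proposition 4.2 provides sets $E'\subset\Gamma'$ and $E\subset\Gamma$ inside the ball of radius $r(m)$ of $\Gamma$, with
$$|E'|\ge m^{k-1/4},\qquad |E|\ge m^{n-1/4}.$$
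It also provides points
$$x_{\gamma'}\in\gamma'F'\cap D_m(M',\eta/3)\quad(\gamma'\in E'),\qquad y_\gamma\in\gamma F\cap D_m(M,\eta/3)\quad(\gamma\in E).$$
Let $z_{\gamma',\gamma}\in Z$ be the image of $(x_{\gamma'},y_\gamma)$.

A section $s\in\mathcal H_m$ lifts to a bounded section on $M'\times M$ that vanishes to order at least $2m$ at $(o',o)$. By Lemma 4.1,
$$|s(z_{\gamma',\gamma})|\le\eta\sup|s|. \tag{8}$$

*Step 3. The lower bound.* Assume that $z_{\gamma_1',\gamma_1}$ and $z_{\gamma_2',\gamma_2}$ are at distance less than $2$. Then there is an $h\in\Gamma'$ with
$$d(hx_{\gamma_1'},x_{\gamma_2'})<2,\qquad d(hy_{\gamma_1},y_{\gamma_2})<2.$$
The actions are proper, so there is a finite symmetric set $S\subset\Gamma$, independent of $m$, such that $h\gamma_1'\in\gamma_2'S$ and $h\gamma_1\in\gamma_2S$. Hence
$$\gamma_1'^{-1}\gamma_1\in S\,\gamma_2'^{-1}\gamma_2\,S.$$
A maximal $2$-separated subset of the points $z_{\gamma',\gamma}$ therefore has at least $|E'^{-1}E|/|S|^2$ elements. By (8) and Lemma 2.4,
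$$C\operatorname{codim}\mathcal H_m\ \ge\ |E'^{-1}E|\ \ge\ \frac{m^{k+n-1/2}}{\Phi_\Gamma(r(m))}.$$
In both cases (a) and (b) we have $\Phi_\Gamma(r(m))=m^{o(1)}$. This contradicts (7). ∎

### 4.C. The two corollaries

*Proof of Corollary 1.5.* The manifold $X$ is projective [BDET24]. By Lemma 2.3(i) its universal cover has a hyperbolic potential, with $\psi=0$ in the Kähler hyperbolic case. By Lemma 2.2 we have $\log\Phi_{\pi_1(X)}(r)=o(r)$. Now apply Theorem 1.3(a). ∎

*Proof of Corollary 1.6.* We may assume that the cover $Y'\to Y$ is Galois. Let $V$ be a desingularisation of the image of $Y'$ under the given morphism. By Corollary 1.5, $V$ has a nonzero symmetric differential of positive degree.

Its pull-back by the dominant rational map $Y'\dashrightarrow V$ is nonzero and is holomorphic outside a set of codimension two. Hence it extends to $Y'$. The product of its Galois conjugates is nonzero and invariant, so it descends to $Y$. ∎
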